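\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\va}{\mathbf{a}}
\newcommand{\vb}{\mathbf{b}}
\newcommand{\vh}{\mathbf{h}}
\newcommand{\vp}{\mathbf{p}}
\newcommand{\vt}{\mathbf{t}}
\newcommand{\vu}{\mathbf{u}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\vw}{\mathbf{w}}
\newcommand{\vx}{\mathbf{x}}
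\newcommand{\vy}{\mathbf{y}}
\newcommand{\vz}{\mathbf{z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\eps}{\varepsilon}
\newcommand{\intd}{\,\mathrm{d}}

\begin{document}

\title[An exponential improvement in Birch's theorem]{An exponential improvement in Birch's theorem on forms in many variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Hasse principle for non-singular integral forms of sufficiently large degree $d$ in at least $1.908^d$ variables. The bounds of Birch, of Browning and Prendiville, and of Diao and Wurzinger all exceed $2^d$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
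\tableofcontents

\section{Introduction}

This paper concerns the integral solutions of the equation
\begin{equation}\label{eq}
F(x_1,\dots,x_n)=0,
\end{equation}
where $F$ is a form of large degree $d$ with integer coefficients. Write $\sigma$ for the dimension of the affine variety $\nabla F=\mathbf 0$, so that non-singular forms have $\sigma=0$. The \emph{smooth Hasse principle} for $F$ asserts that \eqref{eq} has a non-singular integral solution as soon as it has non-singular solutions over $\R$ and over every $\Q_p$. Birch \cite{birch} established this by the circle method when
$$
n-\sigma>(d-1)2^d.
$$

Browning and Prendiville \cite{BP} improved Birch's condition in all degrees, obtaining $n-\sigma\geq(d-\frac12\sqrt d)2^d$. Diao and Wurzinger sharpened this to $(d-\sqrt d+O(1))2^d$ in \cite{DW1}, and have recently shown in \cite{DW2} that
\begin{equation}\label{eq:DW}
n-\sigma\geq 2^{d+1}-3
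\end{equation}
suffices. More is known for cubic forms, for which we refer to the introduction of \cite{DW2}. Over $\F_q(t)$, with $q$ large and characteristic exceeding $d$, Hase-Liu \cite{HL} treats non-singular forms in $O(d^2)$ variables. His argument relies on the exponential sums being complete sums over a finite field.

Each of the above conditions over $\Q$ contains the factor $2^d$, which is the cost of differencing about $d$ times. We lower the base of the exponential.

\begin{theorem}\label{t:hasse}
There is an absolute constant $d_0$ such that every integral form of degree $d\geq d_0$ with
$$
n-\sigma\geq 1.908^d
$$
satisfies the smooth Hasse principle.
\end{theorem}

This follows from an asymptotic formula. Put
$$
\fh(\mu):=(1+\mu)\log(1+\mu)-\mu\log\mu,
$$
and let $\lambda=0.0685\ldots$ be the unique solution in $(0,\frac13)$ of
\begin{equation}\label{eq:lambda}
\fh(3\lambda)=(1-3\lambda)\log 2.
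\end{equation}
Then $2^{1-\lambda}=1.9072\ldots$.

\begin{theorem}\label{t:asymp}
Let $\eta>0$, let $d$ be sufficiently large in terms of $\eta$, and suppose that $n-\sigma\geq(2^{1-\lambda}+\eta)^d$. For any smooth compactly supported $\omega:\R^n\to\R$ we have
$$
N_\omega(F;P):=\sum_{\substack{\vx\in\Z^n\\F(\vx)=0}}\omega(\vx/P)=\mathfrak S\mathfrak I P^{n-d}+O_{F,\omega}\bigl(P^{n-d-\frac1{4d}}\bigr).
$$
Here $\mathfrak S$ and $\mathfrak I$ are the singular series and singular integral \eqref{eq:SI}, both of which converge absolutely.
\end{theorem}

The proof has two parts. The first uses van der Corput differencing with shifts divisible by factors of a denominator, as in Heath-Brown \cite{HB}, together with a variance bound for the frequencies that have no well-factorable approximation, as in Jutila \cite{jutila}. This combination is the basis of Diao and Wurzinger's proof of \eqref{eq:DW}. We stop after about $(1-\lambda)d$ differences, which leaves a set of frequencies whose denominators have a large prime factor.

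The second part treats these frequencies, and is the main new ingredient. We restrict $F$ to translates of a fixed subspace of dimension at most about $3\lambda d$. Certain coefficients of the restriction are equidistributed, and we show that this forces almost square-root cancellation, whatever the coefficients of lower degree may be. The idea of combining a high moment with a union bound over the uncontrolled coefficients occurs in work of Ben-Eliezer, Hod and Lovett \cite{BHL} and of Wooley \cite{wooley}. In our setting the high moments are dominated by subvarieties. We remove their contribution by an algebraic version of the broad--narrow decomposition of Bourgain and Guth \cite{BG}.

The constant $d_0$ is very large, and we do not improve on \eqref{eq:DW} in small degrees. One expects the asymptotic formula to hold in a number of variables that is polynomial, indeed linear, in $d$. We have not been able to prove any subexponential bound. Remark \ref{remark} explains where our constant comes from.

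\section{Preliminaries}\label{s:prelim}

Throughout, $d$ is sufficiently large, $F$ is fixed and $P\to\infty$. We put
$$
B:=n-\sigma,\qquad J:=\lfloor\sqrt d\rfloor,\qquad \delta:=\lfloor d/\sqrt{\log d}\rfloor
$$
and
$$
H:=P^{1/d},\quad T:=\lfloor P/H^2\rfloor,\quad Z:=H^{1/4},\quad R:=P^{\lambda d},\quad Q:=P^d/R.
$$
A \emph{weight} is a smooth complex function on some $\R^N$ which is supported in $|\vy|\ll1$ and each of whose derivatives is $O(1)$. It may depend on $P$ and other parameters, provided that these bounds do not. Implied constants may depend on these bounds, on $F$ and on an arbitrarily small $\eps>0$. A quantity is \emph{negligible} if it is $O_A(P^{-A})$ for every $A$. An integer is \emph{$y$-smooth} if its prime factors are at most $y$.

For a weight $\omega$ and a real polynomial $f$ write
$$
\Sigma(\omega,f):=P^{-n}\sum_{\vx\in\Z^n}\omega(\vx/P)e(f(\vx)),\qquad S(\alpha):=\Sigma(\omega,\alpha F).
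$$
Thus $N_\omega(F;P)=P^n\int_{\R/\Z}S(\alpha)\intd\alpha$. Define the \emph{heights}
$$
\cH(\beta;X):=\min_{s\in\N}\,(s+X\|s\beta\|),\qquad \cH(\alpha):=\cH(\alpha;P^d),
$$
and let $s(\alpha)$ be the least $s$ attaining the minimum in $\cH(\alpha)$. With $s=s(\alpha)$ we can write
\begin{equation}\label{eq:rep}
\alpha=a/s+\theta,\qquad (a,s)=1,\qquad \cH(\alpha)=s(1+|\theta|P^d).
\end{equation}
Conversely, any reduced representation $\alpha=a/s+\theta$ with $s(1+|\theta|P^d)\leq P^{d/3}$ is this one, since distinct fractions $a/s$ and $a'/s'$ differ by at least $1/(ss')$. Dirichlet's theorem gives $\cH(\alpha)\leq2P^{d/2}$.

The major arcs are $\mathfrak M:=\{\alpha:\cH(\alpha)\leq Z\}$, and $\mathfrak m$ is their complement. We call $\alpha$ \emph{regular} if $\|q\alpha\|\leq1/R$ for some $Z$-smooth $q\leq Q$. In \S\ref{s:exp} we bound $S(\alpha)$ when $\alpha$ is regular, or has moderate height and a $T$-smooth denominator. The other denominators are counted in \S\ref{s:minor}, and their contribution is estimated using the result of \S\ref{s:random}. The major arcs are treated in \S\ref{s:major}.

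\medskip

We begin by recording four known results.

\begin{lemma}\label{l:known}\
\begin{enumerate}[\rm(i)]
\item Let $V\subset\A^N$ be a variety of dimension at most $j$ over a field, whose components have total degree $O(1)$. For any finite non-empty subset $\cA$ of the field we have $\#(V\cap\cA^N)\ll_N(\#\cA)^j$.
\item {\rm(Deligne \cite{deligne}, Katz \cite{katz}.)} Let $f\in\F_p[x_1,\dots,x_N]$ have degree $j$, with $2\leq j<p$. If the gradient of its leading form vanishes in codimension at least $b$, then $p^{-N}\sum_{\vx}e(f(\vx)/p)\ll_{N,j}p^{-b/2}$.
\item {\rm(Davenport \cite[Lemma 12.6]{dav}.)} For a real symmetric $n\times n$ matrix $A$, let $N(U,\tau)$ count the $\vh\in\Z^n$ with $|\vh|<U$ and $\|(A\vh)_l\|<\tau$ for all $l$. If $U>1$, $0<\tau\leq1/U$ and $0<\theta\leq1$, then $N(U,\tau)\ll_n\theta^{-n}N(\theta U,\theta\tau)$.
\item {\rm(Dickman's theorem.)} For $1\leq X\leq P^d$ there are $\gg X$ positive $Z$-smooth integers up to $X$.
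\end{enumerate}
\end{lemma}

We also use three simple observations. First, a $T$-smooth integer $s$ is a product of at most $2\log_Ts+1$ integers not exceeding $T$, as one sees by merging factors until any two have product greater than $T$. Secondly, an affine cone has codimension at least $b$ if its intersection with some linear subspace has codimension at least $b$ in that subspace. Thirdly, Bertini's theorem provides an integral $n\times B$ matrix $L$ for which
$$
F_*(\vy):=F(L\vy)
$$
is non-singular.

Write $\Delta_{\vh}f(\vx):=f(\vx+\vh)-f(\vx)$ and $\partial_{\vh}:=\vh\cdot\nabla$. The next result is a smoothed and iterated form of the dilated differencing inequality in \cite[\S2]{DW2}.

\begin{lemma}[Differencing]\label{l:diff}
Let $1\leq k\leq d$, and let $q_i\in\N$ and $H\leq H_i\leq P/q_i$ for $1\leq i\leq k$. There are non-negative weights $\phi_i$ supported in $(-1,1)^n$ such that
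$$
|\Sigma(\omega,f)|^{2^k}\ll\sum_{\vh_1,\dots,\vh_k\in\Z^n}\ \prod_{i=1}^k\frac{\phi_i(\vh_i/H_i)}{H_i^n}\ \Sigma(\omega_{\underline\vh},\Delta_{q_1\vh_1}\cdots\Delta_{q_k\vh_k}f).
$$
Here the right side is non-negative, and $\omega_{\underline\vh}(\vy)$ is the product over $\boldsymbol\epsilon\in\{0,1\}^k$ of $\omega(\vy+\sum_i\epsilon_iq_i\vh_i/P)$ or its conjugate.
\end{lemma}

\begin{proof}
Fix a non-negative bump function $\phi$ supported in $[-\frac13,\frac13]^n$. Replace $\vx$ by $\vx+q_1\vu$, average over $\vu$ with probabilities proportional to $\phi(\vu/H_1)$, and apply Cauchy's inequality to the sum over $\vx$. This gives the case $k=1$, with $\phi_1(\vy)=H_1^{-n}\sum_{\vu}\phi(\vu/H_1)\phi(\vu/H_1+\vy)$. The general case follows by Cauchy's inequality and induction.
\end{proof}

\begin{lemma}[Completion]\label{l:poisson}
Let $W$ be a weight on $\R^N$, let $\psi\in\Z[\vy]$, and let $\phi\in\R[\vy]$ have degree at most $d$ and coefficients $O(\Gamma)$, where $\Gamma\geq1$. If $s\Gamma\leq U/Z$, then up to a negligible error
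$$
U^{-N}\sum_{\vy\in\Z^N}W\Bigl(\frac{\vy}U\Bigr)e\Bigl(\frac{\psi(\vy)}s+\phi\Bigl(\frac{\vy}U\Bigr)\Bigr)
=s^{-N}\sum_{\vy\bmod s}e\Bigl(\frac{\psi(\vy)}s\Bigr)\int W(\vy)e(\phi(\vy))\intd\vy.
$$
\end{lemma}

\begin{proof}
Apply Poisson summation in each class modulo $s$. At a frequency $\vv\neq\mathbf 0$ the phase has gradient $\gg U|\vv|/s\geq Z\Gamma|\vv|$, so repeated integration by parts disposes of these terms.
\end{proof}

The complete sums and integrals must be estimated without losing a factor $2^d$ in the exponent. Bounds of this type are known through the theory of log canonical thresholds; see Nguyen \cite{nguyen}, for example. We need uniformity in the lower order terms, and give a direct proof.

\begin{lemma}\label{l:sublevel}
Let $\mathcal O$ be $[0,1]\subset\R$ or $\Z_p\subset\Q_p$, with its usual probability measure. Let $g_1,\dots,g_B$ be polynomials over the ambient field with $\deg(g_i-\partial_iF_*)<d-1$. For $\tau>0$, the set $\cA$ of $\vy\in\mathcal O^B$ with $\max_i|g_i(\vy)|\leq\tau$ has measure $O(\tau^{B/(2d)})$, uniformly in $p$ and the $g_i$.
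\end{lemma}

\begin{proof}
We may assume that $\tau\leq1$ and that $\cA$ has measure $\mu>0$. Pigeon-hole the measures of the fibres dyadically, starting from the last coordinate. This gives $\mu_1,\dots,\mu_B$ with $\prod\mu_i\gg\mu^2$, and a non-empty $\cA'\subset\cA$, with the following property. Whenever $(y_1,\dots,y_{i-1})$ extends to a point of $\cA'$, the $y_i$ for which $(y_1,\dots,y_i)$ does so have measure at least $\mu_i$.

A monic polynomial of degree $j$ in one variable has absolute value at least $t^j$, except within distance $t$ of a root. By induction on the number of variables, a polynomial with leading term $\vy^{\va}$ therefore has supremum $\gg_{\va}\prod\mu_i^{a_i}$ on $\cA'$. Here we use the lexicographic order with $y_B>\dots>y_1$. Let $\Lambda$ be a large constant and list the $N$ monomials of degree at most $\Lambda$ in increasing order. The mean of each $a_i$ over these is $\Lambda/(B+1)$. Choosing points one at a time, so as to make each leading minor large, we find $\vy_1,\dots,\vy_N\in\cA$ with
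$$
|\det(\vy_j^{\va})|\gg\mu^{2N\Lambda/(B+1)}.
$$

The $\partial_iF_*$ form a regular sequence, so $\Q[\vy]$ is free over $\Q[\partial_1F_*,\dots,\partial_BF_*]$ on a finite set of monomials $\vy^{\va}$. The corresponding products $\vy^{\va}\prod g_i^{b_i}$ of degree at most $\Lambda$ form a basis of the polynomials of degree at most $\Lambda$. The transition matrix from the monomials is block triangular, and its determinant is a non-zero integer independent of the lower order terms of the $g_i$. The mean degree in this basis is $B\Lambda/(B+1)$. Hence the mean of $\sum_i b_i$ is at least $B\Lambda/(d(B+1))$ if $\Lambda$ is large enough. It follows that $|\det(\vy_j^{\va})|\ll\tau^{NB\Lambda/(d(B+1))}$, and we compare the two bounds.
\end{proof}

\begin{lemma}[Local bounds]\label{l:local}
Let $\psi$ be a polynomial in $B$ variables with leading form $\kappa F_*$.
\begin{enumerate}[\rm(i)]
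\item If $\psi$ and $\kappa$ are integral and $(\kappa,s)\mid d!$, then $s^{-B}\sum_{\vy\bmod s}e(\psi(\vy)/s)\ll s^{-B/(8d)}$.
\item If $\psi$ has real coefficients of size $O(|\kappa|)$ and $W$ is a weight, then $\int We(\psi)\ll(1+|\kappa|)^{-B/(8d)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), by multiplicativity it suffices to obtain $O(p^{-jB/(6d)})$ when $s=p^j\nmid d!$. For $j=1$ this follows from Lemma \ref{l:known}(ii), apart from finitely many $p$ for which it is trivial. For $j\geq2$, split into classes modulo $p^{\lceil j/2\rceil}$. Only the classes with $p^{\lfloor j/2\rfloor}\mid\nabla\psi(\vy)$ contribute, and we apply Lemma \ref{l:sublevel} to $g_i=\partial_i\psi/\kappa$.

For (ii), suppose that $|\kappa|\geq1$, and cut off smoothly the region $|\nabla\psi|\ll|\kappa|^{2/3}$. It has measure $O(|\kappa|^{-B/(6d)})$ in the support of $W$, by Lemma \ref{l:sublevel}. On the rest, each integration by parts saves $|\kappa|^{1/3}$.
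\end{proof}

We next choose the subspace along which $F$ will be sampled. For $1\leq m\leq d$ and an $n\times m$ matrix $Y$, write
\begin{equation}\label{eq:Fa}
F(\vx+Y\vt)=\sum_{|\va|\leq d}F_{\va}(\vx)\vt^{\va},\qquad M:=\binom{m+d}{d}.
\end{equation}
For multi-indices, $|\va|$ means $a_1+\dots+a_m$. There are $M$ terms in the sum, and $F_{\va}$ is a form of degree $d-|\va|$.

\begin{lemma}\label{l:Y}
There is an integral $Y$ with the following property. For each large prime $r$, each $0\leq l\leq d-2$ and each non-zero vector $(b_{\va})_{|\va|=l}$ over $\F_r$, the gradient of $\sum b_{\va}F_{\va}$ vanishes in codimension at least $B-M$ over $\F_r$.
\end{lemma}

\begin{proof}
Work first over $\C$ and fix $\vb\neq\mathbf 0$. The equations $\sum b_{\va}\nabla F_{\va}(\vx)=\mathbf 0$ define a cone in the variables $(\vx,Y)$. On the subspace $Y=(u_1\vx,\dots,u_m\vx)$ we have $\nabla F(\vx+Y\vt)=(1+\vu\cdot\vt)^{d-1}\nabla F(\vx)$. For general $\vu$ the equations therefore reduce to $\nabla F(\vx)=\mathbf 0$, so the cone has codimension at least $B$. Letting $\vb$ vary, we deduce that for general $Y$ the solutions $(\vb,\vx)$ with $\vb\neq\mathbf 0$ have dimension at most $\sigma+M$. Choose an integral $Y$ for which this holds for every $l$. The bound persists modulo all large primes.
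\end{proof}

We fix such a $Y$ for each $m$. The last two lemmas of this section are needed in \S\ref{s:random}. The first is an instance of the transfer principle of Ax and Kochen \cite{AK}.

\begin{lemma}[Transfer]\label{l:transfer}
Given $N$, there is a constant $C$ such that the following hold for all primes $r>C$.
\begin{enumerate}[\rm(i)]
\item Let $f,m,h\leq N$, and let $\vp\in(\Z/r^f\Z)[t_1,\dots,t_m]^h$ have degree at most $N$. There is a polynomial map $\vw:\F_r^m\times\F_r^{(f-1)m}\to\F_r^h$ of degree at most $N$ such that, whenever $\vp(\vt)=r^{f-1}\vv$, we have $\vv\equiv\vw(\vt,\vt')\pmod r$ for some $\vt'$.
\item Let $\Phi$ and $\pi$ be polynomial maps over $\F_r$ with the same domain, whose degrees and numbers of variables and components are at most $N$. Then $\pi$ takes at most $C$ values on the set of $\vz$ with $\Phi(\vz)=\mathbf 0$ and $\ker\mathrm d_{\vz}\Phi\subset\ker\mathrm d_{\vz}\pi$.
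\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that (i) fails for infinitely many $r$, with the same $f,m,h$. By \L o\'s's theorem it then fails in a non-principal ultraproduct of the rings $\Z/r^f\Z$. This is a local ring with residue field $k$ of characteristic zero. Its maximal ideal is generated by the class $\varpi$ of $r$, and $\varpi^f=0\neq\varpi^{f-1}$. By Cohen's structure theorem \cite{cohen}, a complete local ring containing $\Q$ contains a copy of its residue field, so the ring is $k[\varpi]/(\varpi^f)$. But here (i) holds, with $\vw$ the coefficient of $\varpi^{f-1}$ in $\vp(\vt_0+\varpi\vt_1+\dots+\varpi^{f-1}\vt_{f-1})$.

If (ii) failed, an ultraproduct would give an example in characteristic zero in which $\pi$ takes infinitely many values. Over the algebraic closure the set in question is constructible, and so is a finite union of smooth irreducible locally closed subvarieties. Their tangent spaces lie in $\ker\mathrm d\Phi$, and hence in $\ker\mathrm d\pi$. Thus $\pi$ is constant on each of them, a contradiction.
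\end{proof}

\begin{lemma}[Growth]\label{l:growth}
Let $\cB\subset\A^m\times\A^h$ be a reduced variety over an algebraically closed field $k$. Suppose that the projection of each component to $\A^m$, with coordinates $\vt$, has dimension at least $\delta$. Let $V_0$ be a subspace of the coordinate ring $k[\cB]$, and let $V_j$ be the span of $k[\vt]_{\leq j}V_0$. If $\dim V_{J-1}\leq5^d$, then
$$
\dim V_0\leq d^{-20}\dim V_{J-1}.
$$
\end{lemma}

\begin{proof}
Choose linear forms $l_1,\dots,l_\delta$ in $\vt$ that are algebraically independent on every component. Then $k[\cB]$ is torsion-free over $A=k[l_1,\dots,l_\delta]$, so $AV_0$ embeds in a free $A$-module. Fix a monomial order there, and let $\cA_j$ be the set of leading monomials of the span of $A_{\leq j}V_0$. This is a subset of a disjoint union of copies of $\Z_{\geq0}^\delta$, with $\#\cA_0=\dim V_0$ and $\#\cA_j\leq\dim V_j$. Moreover $\cA_{j+1}$ contains $\cA_j$ and its translates by the unit vectors.

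By the Loomis--Whitney inequality, a set of $N$ points in $\Z^\delta$ meets at least $N^{1-1/\delta}$ lines in some coordinate direction. Each such line gains a point, so $\#\cA_{j+1}\geq(1+5^{-d/\delta})\#\cA_j$ for $j<J-1$. Finally $(1+5^{-d/\delta})^{J-1}\geq d^{20}$ for large $d$.
\end{proof}

\section{Exponential sum estimates}\label{s:exp}

We first bound $S(\alpha)$ when differencing reduces $\alpha$ to a frequency of small height.

\begin{lemma}\label{l:slice}
Let $1\leq k\leq d$, and let $q_i\in\N$ and $q_i\leq U_i\leq T$ for $1\leq i\leq k$. Put $q=\prod q_i$ and $X=P^d/\prod U_i$. If $\cH(q\alpha;X)\leq Z^2$, then
$$
|S(\alpha)|^{2^k}\ll\cH(q\alpha;X)^{-B/(8d)}.
$$
\end{lemma}

\begin{proof}
Write $q\alpha=b/s+\theta$, with $(b,s)=1$ and $\cH(q\alpha;X)=s(1+|\theta|X)$. Apply Lemma \ref{l:diff} with $H_i=P/U_i\geq H^2$. The resulting phase is $q\alpha\Psi$, where
$$
\Psi(\vx,\vh_1,\dots,\vh_k):=q^{-1}\Delta_{q_1\vh_1}\cdots\Delta_{q_k\vh_k}F(\vx).
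$$
This is an integral form of degree $d$, each monomial of which involves every $\vh_i$.

Choose integers $l_i\in[H_i/H,2H_i/H]$ with $l_i\equiv1\pmod s$, for $1\leq i\leq k$. Consider the polynomial in one variable
$$
\pi(z):=(ql_1\cdots l_k)^{-1}\Delta_{q_1l_1}\cdots\Delta_{q_kl_k}z^d.
$$
It has non-negative integer coefficients, and its $(d-k)$th difference is the constant $d!$. So the greatest common divisor of its values divides $d!$. By the Chinese remainder theorem there is an integer $l_0\in[P/H,2P/H]$ with $(\pi(l_0),s)\mid d!$.

Now replace $\vx$ by $\vx+l_0L\vy$ and $\vh_i$ by $\vh_i+l_iL\vy$, and average smoothly over $\vy\in\Z^B$ with $|\vy|\leq H$. We find that for some fixed $\vx\ll P$ and $\vh_i\ll H_i$,
$$
|S(\alpha)|^{2^k}\ll H^{-B}\Bigl|\sum_{\vy}W(\vy/H)e\bigl((b/s+\theta)\psi(\vy)\bigr)\Bigr|.
$$
Here $W$ is a weight and $\psi\in\Z[\vy]$ is the result of the substitution in $\Psi$. The coefficients of $\psi(H\vy)$ are $O(H_1\cdots H_kP^{d-k})=O(X)$. The leading form of $\psi$ is $\kappa F_*$, where $\kappa=l_1\cdots l_k\pi(l_0)$ satisfies $\kappa H^d\asymp X$ and $(\kappa,s)\mid d!$. The result follows from Lemmas \ref{l:poisson} and \ref{l:local}.
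\end{proof}

\begin{proposition}[Smooth denominators]\label{p:smooth}
Assume that
\begin{equation}\label{eq:B1}
B\geq d^42^{(1-\lambda)d}.
\end{equation}
Suppose that $\alpha$ is regular, or else that $\cH(\alpha)\leq P^{d/5}$ and $s(\alpha)$ is $T$-smooth. Then
$$
S(\alpha)\ll\min\{\cH(\alpha),Z\}^{-8d^2}.
$$
In particular $S(\alpha)\ll P^{-2d}$ if also $\alpha\in\mathfrak m$.
\end{proposition}

\begin{proof}
Suppose that $q\leq Q$ is $Z$-smooth and $\|q\alpha\|\leq1/R$. Put $k=\lceil(1-\lambda)d\rceil+3$. Then $(T/Z)^k\geq Q$, so a greedy factorisation writes $q$ as a product of $k$ integers not exceeding $T$.

We vary the parameters in Lemma \ref{l:slice}, starting from $q_i=U_i=1$. First raise each $U_i$ to $T$, by a factor at most $Z$ at a time. Then build up the above factorisation of $q$, one prime at a time. The height occurring in the lemma starts at $\cH(\alpha)$ and ends at most $1+P^dT^{-k}/R\leq2$. It falls by a factor at most $Z$ at each step, since
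$$
\cH(\beta;X)\leq u\cH(\beta;X/u)\quad(u\geq1),\qquad\cH(\beta;X)\leq u\cH(u\beta;X)\quad(u\in\N).
$$
At some stage it therefore lies between $\min\{\cH(\alpha),Z\}$ and $Z^2$. The lemma now gives the result, as $B\geq64d^32^k$.

For the second case, write $\alpha$ as in \eqref{eq:rep}. If $s$ is $Z$-smooth then $\alpha$ is regular, so suppose that $s$ has a prime factor $p\in(Z,T]$. Put $k=\lfloor d/2\rfloor$. We can write $s/p=q_1\cdots q_k$ with $q_i\leq T$, where at least $\log_T(1+|\theta|P^d)$ of the $q_i$ equal $1$. Apply Lemma \ref{l:diff} with $H_i=H$. The differenced phase is $a\psi(\vx)/p+\phi(\vx/P)$, where $\phi$ has coefficients
$$
\ll|\theta|P^d\prod_i(q_iH/P)\ll1,
$$
and $\psi\in\Z[\vx]$ equals $\partial_{\vh_1}\cdots\partial_{\vh_k}F$ plus terms of degree less than $d-k$.

Over $\F_p$, the cone $\nabla\partial_{\vh_1}\cdots\partial_{\vh_k}F(\vx)=\mathbf 0$ has codimension at least $B$, as we see by intersecting it with $\vh_1=\dots=\vh_k=\vx$. The $(\vh_1,\dots,\vh_k)$ whose fibre has codimension less than $B/2$ therefore form a variety of codimension at least $B/2$. It is defined by integral equations depending only on $F$. By Lemma \ref{l:known}(i), it contains a proportion $O(\min\{H,p\}^{-B/2})$ of the shifts. For the other shifts, Lemmas \ref{l:poisson} and \ref{l:known}(ii) bound the normalised sum over $\vx$ by $O(p^{-B/2})$. Hence $|S(\alpha)|^{2^k}\ll Z^{-B/2}$, which suffices.
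\end{proof}

Our final estimate will give the equidistribution of some of the coefficients in \eqref{eq:Fa}. Note that the degree of $f_1$ below is not restricted by $j$.

\begin{lemma}\label{l:weyl}
Let $s=s_1s_2$, where $s_1$ is $T$-smooth and all prime factors of $s_2$ exceed $T$. Let $\Gamma\geq1$ and $2\log_T(s\Gamma)+4\leq j\leq d$. Suppose that
$$
f(\vx)=\phi(\vx/P)+\frac{f_1(\vx)}{s_1}+\frac1{s_2}\sum_{|\va|\geq d-j}b_{\va}F_{\va}(\vx),
$$
where $\phi$ is real of degree at most $d$ with coefficients $O(\Gamma)$, and $f_1$ and the $b_{\va}$ are integral. If $s_2\nmid b_{\va}$ for some $\va$ with $|\va|=d-j$, then
$$
|\Sigma(\omega,f)|^{2^{j-1}}\ll H^{M-B}.
$$
\end{lemma}

\begin{proof}
We apply Lemma \ref{l:diff} with $k=j-1$. At most $2\log_Ts_1+1$ steps have $H_i=H$ and $q_i\leq T$, these $q_i$ having product $s_1$. A further $\lceil\log_Ts_2\rceil$ steps have $q_i=1$ and $H_i=TH$. The rest, of which there are at least $\log_T\Gamma$, have $q_i=1$ and $H_i=H$.

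After differencing, $f_1/s_1$ becomes integral. The term $\phi$ acquires bounded coefficients and can be absorbed into the weight. What remains is linear in $\vx$, with gradient $s_1\Psi(\underline\vh)/s_2$, where
$$
\Psi(\underline\vh):=\nabla\partial_{\vh_1}\cdots\partial_{\vh_{j-1}}\sum_{|\va|=d-j}b_{\va}F_{\va}.
$$
The sum over $\vx$ is negligible unless $\|s_1\Psi_l(\underline\vh)/s_2\|<H/P$ for every $l$. Apply Lemma \ref{l:known}(iii) with $\theta=1/T$ to each $\vh_i$ with $H_i=TH$. The proportion of shifts satisfying these inequalities is then bounded by a constant times the proportion of $|\vh_i|<H$ with $\|s_1\Psi_l(\underline\vh)/s_2\|<1/s_2$ for every $l$. The latter condition says that $s_2\mid\Psi(\underline\vh)$.

Divide $s_2$ and the $b_{\va}$ with $|\va|=d-j$ by their greatest common divisor. We obtain a congruence $\Psi(\underline\vh)\equiv\mathbf 0$ modulo a prime $r>T$, with a coefficient vector that is non-zero modulo $r$. This defines a cone of codimension at least $B-M$, by Lemma \ref{l:Y} and restriction to the diagonal. Lemma \ref{l:known}(i) completes the proof.
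\end{proof}

\section{Sums over random polynomials}\label{s:random}

In this section $1\leq m\leq d$, $0\leq D\leq d-J$ and $\cT:=\{1,\dots,T\}^m$. The modulus $s$ satisfies $1<s\leq T^d$, and all its prime factors exceed $T$. Implied constants depend only on $d$. Let $\cP_j$ be the group of polynomials in $m$ variables over $\Z/s\Z$ of degree at most $j$. Write $c_s$ for the Ramanujan sum, and put
$$
c_s^*(k):=\sum_{\substack{s'\mid(s,k)\\s'<s}}s'.
$$

\begin{proposition}[Square-root cancellation]\label{p:random}
Fix functions $G_0:\cT\to\Z/s\Z$ and $w:\cT\to\C$, with $|w|\leq W$. Choose $G\in\cP_{D+J}$ uniformly at random. With probability $1-O(T^{-d^2})$, every function $f\in G_0+G+\cP_D$ satisfies
$$
\Bigl|\sum_{\vt\in\cT}w(\vt)c_s(f(\vt))\Bigr|\leq T^{3\delta}\cM(f),
$$
where
$$
\cM(f):=sW+\Bigl(sW\sum_{\vt\in\cT}|w(\vt)|c_s^*(f(\vt))\Bigr)^{1/2}.
$$
\end{proposition}

We prove this simultaneously for a family of subsets of $\cT$. A \emph{flat} is a non-empty set $\cX\subset\cT$ which is the set of common zeros in $\cT$ of a subset of $\cP_D$. Let $\cP_D|_{\cX}$ be the group of functions on $\cX$ induced by $\cP_D$. The \emph{length} $\ell(\cX)$ is the number of prime factors of its order, counted with multiplicity, so that $1\leq\ell(\cX)\leq d4^d$. A strict inclusion of flats increases the length. Hence a flat of length $\ell$ is the smallest flat containing some set of at most $\ell$ of its points, and there are at most $T^{m\ell}$ such flats.

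Given a flat $\cX$, choose a prime $r\mid s$ for which the $r$-torsion subgroup of $\cP_D|_{\cX}$ has the largest dimension, say $h$. Then
\begin{equation}\label{eq:h}
h\leq4^d,\qquad\ell(\cX)\leq dh,\qquad\#\cP_D|_{\cX}\leq s^h.
\end{equation}
A basis of this subgroup consists of the components of $(s/r)\vv$, for some function $\vv:\cX\to\F_r^h$. Put $N:=d^5h$. For $(\vt_1,\dots,\vt_N)\in\cX^N$ and a subspace $E\subset\F_r^h$, define the \emph{excess}
$$
\operatorname{ex}(E):=\#\{i:\vv(\vt_i)\in E\}-2d^5\dim E.
$$
Call $E$ \emph{heavy} if $\operatorname{ex}(E)\geq N/d$, and call the tuple \emph{broad} if no subspace is heavy. A heavy subspace has dimension at most $h/2$. It is also non-zero, because $\cP_D$ contains the constant $s/r$, so that $\vv$ does not vanish.

The next lemma is a mean value estimate for broad tuples. Its proof is a tangent space argument in the spirit of Terracini's lemma.

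\begin{lemma}\label{l:count}
Let $u:\cX\to[0,U]$ and put $\|u\|=\sum_{\vt}u(\vt)$. Consider the sequences of $2N$ pairs $(\vt_i,a_i)\in\cX\times\F_r^*$ such that $(\vt_1,\dots,\vt_N)$ and $(\vt_{N+1},\dots,\vt_{2N})$ are broad and
\begin{equation}\label{eq:relation}
\sum_{i=1}^{2N}a_i\,\vp(\vt_i)\cdot\vv(\vt_i)=0\quad\text{for all }\vp\in\F_r[\vt]_{\leq J}^h.
\end{equation}
The sum of $\prod_iu(\vt_i)$ over these sequences is
$$
\ll T^{(2\delta+9)N}\cM_u^{2N},\qquad\text{where }\cM_u:=\max\{rU,(rU\|u\|)^{1/2}\}.
$$
\end{lemma}

\begin{proof}
Since $r>T$, we can regard $\cT$ as a subset of $\F_r^m$. Reduce the polynomials representing $(s/r)\vv$ modulo the power of $r$ in $s$, and divide them by a unit. Lemma \ref{l:transfer}(i) gives a polynomial map $\vw$ of degree $O(1)$, in at most $dm$ variables, with $\vv(\vt)=\vw(\vt,\vt')$. We fix a choice of $\vt'$ for each $\vt\in\cX$. Let $\cU(\vt)\subset\F_r^h$ be spanned by the values of $\vw$ and its first partial derivatives at $(\vt,\vt')$. Then $\dim\cU(\vt)\leq2d^2$.

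Given one of our sequences, choose a subspace $E_0\subset\F_r^h$ maximising
\begin{equation}\label{eq:E0}
\sum_{i=1}^{2N}\dim(\cU(\vt_i)\cap E_0)-d^{10}\dim E_0.
\end{equation}
Then $\dim E_0\leq4N/d^8$, and $E_0$ is spanned by vectors from the $\cU(\vt)$. There are at most $T^mr^{2d^2}\leq T^{3d^3}$ such vectors, and so at most $T^N$ possibilities for $E_0$.

Among the $\vp\in\F_r[\vt]^h_{\leq J-1}$ with coefficients in $E_0^\perp$, let $I_i$ be the subspace defined by the following condition. For every $j<i$ and every $l\in\F_r[\vt]_{\leq1}$, the polynomial $l\,\vp\cdot\vw$ vanishes together with its first derivatives at $(\vt_j,\vt_j')$. Thus $I_i$ depends only on $E_0$ and $\vt_1,\dots,\vt_{i-1}$, and has codimension at most $8d^3N\leq5^d$. Consider the increasing sequence of varieties
$$
\cB_i:=\{(\vt,\vu)\in\A^m\times\A^h:\vp(\vt)\cdot\vu=0\text{ for all }\vp\in I_i\}
$$
over $\overline\F_r$. Call a component \emph{small} if its projection to $\A^m$ has dimension less than $\delta$, and \emph{large} otherwise. Let $\mathcal L_i$ be the set of $\vt\in\cT$ lying in the projection of a small component of $\cB_i$. B\'ezout's theorem and Lemma \ref{l:known}(i) give $\#\mathcal L_i\ll T^\delta$.

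Let $\cB$ be the union of the large components of $\cB_{2N}$. It contains the large components of every $\cB_i$. Let $E_1$ be spanned by $E_0$ and all $\vu\in\F_r^h$ such that $(\vt,\vu)\in\cB$ for some $\vt$. We apply Lemma \ref{l:growth} with $V_0$ spanned by the linear forms in $\vu$ given by $E_0^\perp$. Since $\dim V_{J-1}$ is at most the codimension of $I_{2N}$, we obtain
$$
\dim E_1-\dim E_0\leq\dim V_0\leq8N/d^{17}.
$$

Call an index $i$ \emph{exceptional} if $\vv(\vt_i)\in E_0$ or $\cU(\vt_i)\cap E_1\not\subset E_0$. Broadness bounds the number of the first kind, and the maximality of \eqref{eq:E0} bounds the number of the second. Together they number at most
$$
2\Bigl(2d^5\cdot\frac{4N}{d^8}+\frac Nd\Bigr)+d^{10}\cdot\frac{8N}{d^{17}}\leq\frac{4N}d.
$$
Any other index is called \emph{old} if $\vt_i\in\mathcal L_i$, and \emph{new} otherwise. For new $i$, the definitions show that
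\begin{equation}\label{eq:new}
\vu\in\cU(\vt_i)\text{ and }\vp(\vt_i)\cdot\vu=0\text{ for all }\vp\in I_i\quad\Longrightarrow\quad\vu\in E_0.
\end{equation}

Fix $E_0$ and the type of each index. We claim that the old and exceptional pairs $(\vt_i,a_i)$ determine the new ones up to $O(1)$ possibilities. To see this, regard $(\vt_i,\vt_i',a_i)$ as independent variables for new $i$, and put $\vu_i=a_i\vw(\vt_i,\vt_i')$. Then \eqref{eq:relation} becomes a polynomial system $\Phi=\mathbf 0$. Let $\pi$ record $\vt_i$ and $\vu_i\bmod E_0$ for all new $i$. At one of our sequences the value of $\pi$ determines the new pairs, because $\vv(\vt_i)\notin E_0$. By Lemma \ref{l:transfer}(ii), it suffices to check that $\ker\mathrm d\Phi\subset\ker\mathrm d\pi$ there.

Take a tangent vector in $\ker\mathrm d\Phi$, and denote derivatives along it by dots. Suppose that $i$ is the largest new index with $\dot\vt_i\neq\mathbf 0$ or $\dot\vu_i\notin E_0$. Differentiate the equation \eqref{eq:relation} belonging to $l\vp$, where $\vp\in I_i$ and $\deg l\leq1$. The earlier indices contribute nothing, by the definition of $I_i$. The later ones contribute nothing, by the choice of $i$. Hence
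$$
l(\vt_i)\,\vp(\vt_i)\cdot\dot\vu_i+\partial_{\dot\vt_i}(l\vp)(\vt_i)\cdot\vu_i=0.
$$
By \eqref{eq:new} we can choose $\vp$ with $\vp(\vt_i)\cdot\vu_i\neq0$. Letting $l$ run over the polynomials vanishing at $\vt_i$, we get $\dot\vt_i=\mathbf 0$. Now take $l=1$ and let $\vp$ vary. Since $\dot\vu_i\in\cU(\vt_i)$, \eqref{eq:new} gives $\dot\vu_i\in E_0$. This contradiction proves the claim.

Suppose that there are $N_1$ new, $N_2$ old and $N_3$ exceptional indices. The exceptional pairs contribute a factor at most $(T^mrU)^{N_3}\leq T^{8N}\cM_u^{N_3}$. If $N_2\leq N_1$, we sum freely over the old pairs and use the claim. The old and new indices then contribute
$$
\ll(r\|u\|)^{N_2}U^{N_1}=(rU\|u\|)^{N_2}U^{N_1-N_2}\leq\cM_u^{N_1+N_2}.
$$
If $N_2>N_1$, we choose the $\vt_i$ in order, noting that an old $\vt_i$ lies in $\mathcal L_i$. We then choose the old $a_i$ freely and use the claim for the new $a_i$. The contribution is now
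$$
\ll\|u\|^{N_1}(T^\delta rU)^{N_2}=T^{\delta N_2}(rU\|u\|)^{N_1}(rU)^{N_2-N_1}\leq T^{2\delta N}\cM_u^{N_1+N_2}.
$$
The lemma follows on summing over $E_0$ and the $3^{2N}$ assignments of types.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:random}]
For $f=G_0+G+g$, with $g\in\cP_D$, put $z(\vt)=w(\vt)c_s(f(\vt))$. For each flat $\cX$ define
$$
S_{\cX}:=\sum_{\vt\in\cX}z(\vt),\qquad S_{\cX}^*:=\sum_{(\vt_1,\dots,\vt_N)\text{ broad}}z(\vt_1)\cdots z(\vt_N).
$$

We first bound $S^*_{\cX}$ for fixed $\cX$ and $g$. For $b\in\F_r$ we have an expansion
$$
c_s(k+bs/r)=\sum_{a\in\F_r^*}\gamma_a(k)e(ab/r),
$$
with no constant term. Here $|\gamma_a(k)|$ depends only on $k$ modulo $s/r$. Averaging the bound $|c_s(k')|\leq\sum_{s'\mid(s,k')}s'$ over $k'=k+bs/r$ gives
$$
|\gamma_a(k)|\leq2\sum_{s'\mid(s/r,k)}s'\leq\min\{2c_s^*(k),4s/r\}.
$$
Put $u(\vt)=\max_a|w(\vt)\gamma_a(f(\vt))|$ and $U=4sW/r$. Then $\cM_u\leq4\cM(f)$.

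The functions $(s/r)\,\vp\cdot\vv$, with $\vp\in\F_r[\vt]^h_{\leq J}$, form a subgroup of $\cP_{D+J}|_{\cX}$. Condition on the coset of $G|_{\cX}$ modulo this subgroup, which fixes $u$. By orthogonality, the conditional mean of $|S_{\cX}^*|^2$ is at most the sum in Lemma \ref{l:count}. Markov's inequality shows that
\begin{equation}\label{eq:broad}
|S_{\cX}^*|\leq\bigl(4T^{2\delta}\cM(f)\bigr)^N
\end{equation}
fails with probability $O(T^{(9-2\delta)N})=O(T^{-N})$. In fact the stronger event, with $\cM_u$ in place of $4\cM(f)$, depends on $g$ only through $g|_{\cX}$. By \eqref{eq:h}, the probability that \eqref{eq:broad} fails for some $g$ is $O(s^hT^{-N})=O(T^{-d^3\ell(\cX)})$. Summing over the flats, we see that \eqref{eq:broad} holds for all $\cX$ and $g$ with probability $1-O(T^{-d^2})$. We assume this from now on, and fix $g$.

To compare $S_{\cX}^N$ with $S_{\cX}^*$, consider chains $E_1\subsetneq\dots\subsetneq E_j$ of non-zero subspaces spanned by values of $\vv$, allowing $j=0$. There are $O(T^{mh})$ of them. We claim that for each tuple in $\cX^N$,
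\begin{equation}\label{eq:chains}
\sum_{\substack{E_1\subsetneq\dots\subsetneq E_j\\\text{all heavy}}}(-1)^j=
\begin{cases}1,&\text{if the tuple is broad},\\0,&\text{otherwise}.\end{cases}
\end{equation}
The first case is clear. In the second we use the standard involution for a conically contractible poset. Let $E^*$ be a subspace of maximal excess. It is heavy, and is spanned by values of $\vv$. For any $E$ we have
$$
\operatorname{ex}(E+E^*)\geq\operatorname{ex}(E)+\operatorname{ex}(E^*)-\operatorname{ex}(E\cap E^*)\geq\operatorname{ex}(E).
$$
Given a chain of heavy subspaces, let $E$ be its largest member not containing $E^*$, or $E=0$ if there is none. Then $E+E^*$ is heavy and is comparable with every member. Inserting or deleting $E+E^*$ leaves $E$ unchanged, and so defines a sign-reversing involution. This proves \eqref{eq:chains}.

Let $S'$ be the maximum of $|S_{\cX'}|$ over all flats with $\ell(\cX')\leq(1-\frac1{2d})\ell(\cX)$, or $0$ if there are none. If $\dim E\leq h/2$, then $\{\vt\in\cX:\vv(\vt)\in E\}$ is empty or is such a flat. Indeed, it is cut out in $\cX$ by a subgroup of $\cP_D|_{\cX}$ of order $r^{h-\dim E}$, and $h/2\geq\ell(\cX)/(2d)$.

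Suppose that $|S_{\cX}|>T^{1/d^2}S'$, and insert \eqref{eq:chains} into $S_{\cX}^*$. The empty chain contributes $S_{\cX}^N$. Any other contributing chain has $\dim E_j\leq h/2$. It divides $\cX$ into $j+1$ parts, according to the first $E_i$, if any, that contains $\vv(\vt)$. The sum of $z$ over each of the $j$ inner parts is at most $2S'$ in absolute value, and over the outer part at most $2|S_{\cX}|$. Whether the $E_i$ are heavy depends only on the parts in which the points lie, and it forces at least $N/d$ points into inner parts. The chain therefore contributes $O(1)$ products of these sums, each of size $O(T^{-N/d^3}|S_{\cX}|^N)$. Since $N/d^3=d^2h>mh$, we obtain $S_{\cX}^*=S_{\cX}^N(1+O(1/T))$.

In view of \eqref{eq:broad}, every flat satisfies
$$
|S_{\cX}|\leq\max\{T^{1/d^2}S',\,8T^{2\delta}\cM(f)\}.
$$
We iterate this, starting from $\cX=\cT$. As $d4^d(1-\frac1{2d})^{4d^2}<1$, there are at most $4d^2$ steps. Hence $|S_{\cT}|\leq8T^{2\delta+4}\cM(f)$, which suffices.
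\end{proof}

\section{The minor arc bound}\label{s:minor}

This section is devoted to the following estimate.

\begin{lemma}\label{l:minor}
Under the hypotheses of Theorem \ref{t:asymp} we have
$$
\int_{\mathfrak m}S(\alpha)\intd\alpha\ll P^{-d-1}.
$$
\end{lemma}

We start by counting the denominators of the irregular frequencies. The variance calculation is of the kind used in \cite{jutila} and \cite[\S3]{DW2}. We then use the fact that smooth multiples of an irregular frequency are almost irregular.

\begin{lemma}\label{l:irregular}
Every irregular $\alpha$ has $\cH(\alpha)\ll R^2P^\eps$. As $\alpha$ runs over the irregular frequencies with $K<\cH(\alpha)\leq2K$, the denominator $s(\alpha)$ takes $O(R^2P^\eps/K)$ values.
\end{lemma}

\begin{proof}
For $1\leq X\leq Q$, let $\mathcal E(X)$ be the set of $\beta$ with $\|q\beta\|>1/R$ for every $Z$-smooth $q\leq X$. Fix a smooth $\phi\geq0$ of integral $1$, supported in $[-\frac12,\frac12]$, and consider
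$$
\sum_q\sum_{l\in\Z}R\phi(R(q\beta+l))=\sum_q\sum_{l\in\Z}\widehat\phi(l/R)e(lq\beta),
$$
where $q\leq X$ is $Z$-smooth. This function of $\beta$ has mean $\gg X$. Its variance is $O(XRP^\eps)$, by Parseval's identity and the divisor bound. It therefore vanishes on a set of measure $O(RP^\eps/X)$, and this set contains all points within $1/(2RX)$ of $\mathcal E(X)$. Hence a $1/(RX)$-separated subset of $\mathcal E(X)$ has $O(R^2P^\eps)$ elements.

Let $\alpha$ be irregular with $K<\cH(\alpha)\leq2K$. Points of $\mathfrak M$ are regular, so $U:=K/2$ satisfies $1\leq U\leq P^{d/2}\leq Q$. For $Z$-smooth $u\leq U$, the points $u\alpha$ lie in $\mathcal E(X)$, where $X=Q/U$. The definition of the height gives $\|v\alpha\|>UP^{-d}=1/(RX)$ for $1\leq v\leq U$, so these points are $1/(RX)$-separated. There are $\gg U$ of them, whence $K\ll R^2P^\eps$. In particular $K\leq P^{d/6}$.

Only $O(P^\eps)$ integers up to $U$ are composed of primes dividing $s(\alpha)$. So $\gg UP^{-\eps}$ of our $u$ are coprime to $s(\alpha)$. For these, $u\alpha$ lies within $K^2P^{-d}$ of a reduced fraction with denominator $s(\alpha)$. Fractions of this kind with different denominators are at least $1/(4K^2)$ apart. Taking one $\alpha$ for each denominator, we therefore still obtain a $1/(RX)$-separated subset of $\mathcal E(X)$. This proves the second assertion.
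\end{proof}

We next estimate the contribution of a single denominator. By a \emph{kernel} we mean a function $\varphi(u)=\int_{-1}^1\psi(v)e(uv)\intd v$, with $\psi\ll1$ and $\varphi(u)\ll(1+|u|)^{-2}$. For $\Gamma\geq1$ put $\Theta=\Gamma P^{-d}$ and
\begin{align*}
I(s,\Gamma)&:=P^d\sum_{\substack{a\bmod s\\(a,s)=1}}\int_{-\Theta}^{\Theta}\psi(\theta/\Theta)S(a/s+\theta)\intd\theta\\
&=\Gamma P^{-n}\sum_{\vx\in\Z^n}\omega(\vx/P)c_s(F(\vx))\varphi(\Theta F(\vx)).
\end{align*}

\begin{proposition}[Large prime factors]\label{p:rough}
Let $1\leq K\leq P^{d/6}$ and $1\leq m\leq d$, with $T^m\geq KT^{8\delta}$. Assume \eqref{eq:B1} and
\begin{equation}\label{eq:B2}
B\geq d^3\,2^{2\log_TK+J}\binom{m+d}d.
\end{equation}
For any weight and kernel, and any $s$ and $\Gamma$ with $s\Gamma\leq K$, we have $I(s,\Gamma)\ll1$. If $s$ is not $T$-smooth, then
\begin{equation}\label{eq:rough}
I(s,\Gamma)\ll T^{4\delta}(K/T^m)^{1/2}.
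\end{equation}
\end{proposition}

\begin{proof}
Write $s=s_1s_2$ as in Lemma \ref{l:weyl}. We use induction on the number of prime factors of $s_2$, counted with multiplicity, which is less than $d$. If $s_2=1$, then Proposition \ref{p:smooth} gives
$$
S(a/s+\theta)\ll s^{-2}(1+|\theta|P^d)^{-2}+P^{-2d},
$$
and so $I(s,\Gamma)\ll1$. If $s_2>1$ it suffices to prove \eqref{eq:rough}, whose right side lies between $P^{-d}$ and $1$.

Let $\cA\omega(\vy):=T^{-m}\sum_{\vt\in\cT}\omega(\vy-Y\vt/P)$. The operator $1-\cA$ maps a weight to $T/P$ times a weight. Thus $\omega':=\sum_{0\leq i<d^2}(1-\cA)^i\omega$ is a weight with $\cA\omega'=\omega+O(P^{-2d})$. Fix a non-zero weight $\omega_0\geq|\omega'|$ independent of $P$, and let $\vx\in\Z^n$ be random, with probabilities proportional to $\omega_0(\vx/P)$. Replacing $\omega$ by $\cA\omega'$ and changing variables, we get
\begin{equation}\label{eq:sample}
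I(s,\Gamma)\ll\Gamma T^{-m}\,\E\Bigl|\sum_{\vt\in\cT}c_s(F(\vx+Y\vt))\varphi(\Theta F(\vx+Y\vt))\Bigr|+P^{-d}.
\end{equation}

We wish to condition on the approximate sizes of the $F_{\va}(\vx)$, and do so by adding noise. Fix an even Schwartz probability density $\rho$ such that $\widehat\rho$ has compact support and $\widehat\rho\geq\frac12$ on $[-2,2]$. Let the $\xi_{\va}$, for $|\va|\leq d$, have density $\rho$ and be independent of each other and of $\vx$. Put
$$
\widetilde F_{\va}:=\Theta T^{|\va|}F_{\va}(\vx)+\xi_{\va},\qquad\xi(\vt):=\sum_{\va}\xi_{\va}(\vt/T)^{\va}.
$$
The function $\chi_{\vt}(v):=\E\,e(v\xi(\vt))$ has bounded derivatives and is at least $2^{-M}$ on $[-2,2]$. So $1/\chi_{\vt}$ agrees with a weight on $[-1,1]$. It follows that $\varphi_{\vt}(u):=\int_{-1}^1\psi(v)\chi_{\vt}(v)^{-1}e(uv)\intd v$ is a kernel, uniformly in $\vt$, and that
\begin{equation}\label{eq:noise}
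\E\,\varphi_{\vt}(u+\xi(\vt))=\varphi(u),\qquad\E\,|\varphi_{\vt}(u+\xi(\vt))|\ll(1+|u|)^{-2}.
\end{equation}
The expectation in \eqref{eq:sample} is therefore at most $\E|\sum_{\vt}w(\vt)c_{s_2}(F(\vx+Y\vt))|$, where
$$
w(\vt):=c_{s_1}(F(\vx+Y\vt))\,\varphi_{\vt}\Bigl(\sum_{\va}\widetilde F_{\va}(\vt/T)^{\va}\Bigr)\ll s_1.
$$

Put $j_0=\lceil2\log_TK\rceil+4$ and $D=d-J-j_0\geq0$. Modulo $s_2$, write $F(\vx+Y\vt)=G_0+G+g$, where the three summands contain the terms with $|\va|>D+J$, with $D<|\va|\leq D+J$ and with $|\va|\leq D$, respectively. Let $\cI$ be the collection consisting of $G_0$, all the $\widetilde F_{\va}$ and all the $F_{\va}(\vx)\bmod s_1$. It determines $w$. We claim that the law of $(\cI,G)$ is within $O(T^{-d^2})$, in total variation, of the product of the law of $\cI$ and the uniform law for $G$.

Both laws have densities on the product of $\R^M$ and a finite group of order at most $s^M$. Their Fourier transforms agree at the characters that do not involve $G$. At any other character the second transform vanishes. The first is a product of values of $\widehat\rho$ times $\E\,e(f(\vx))$, where $f$ satisfies the hypotheses of Lemma \ref{l:weyl} for some $j_0\leq j<j_0+J$. Here we use the compact support of $\widehat\rho$, and the fact that $\Theta T^{|\va|}F_{\va}(P\vx)$ has coefficients $O(\Gamma)$. By that lemma and \eqref{eq:B2}, we have $\E\,e(f(\vx))\ll P^{-3dM}$. Fourier inversion shows that the densities differ by $O(P^{-3dM})$. The region $\max_{\va}|\widetilde F_{\va}|\leq P^d$ has measure at most $P^{2dM}$, and both laws give negligible mass to its complement. Since $M>d$, the claim follows.

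The event in Proposition \ref{p:random} depends only on the class of the random polynomial modulo $\cP_D$. We may therefore apply that result with modulus $s_2$, for each value of $\cI$, and use the claim. With probability $1-O(T^{-d^2})$ we obtain
$$
\sum_{\vt}w(\vt)c_{s_2}(F(\vx+Y\vt))\ll T^{3\delta}\bigl(s+(s\,\Xi)^{1/2}\bigr),
$$
where $\Xi:=\sum_{\vt}|w(\vt)|c^*_{s_2}(F(\vx+Y\vt))$. On the complementary event we use the trivial bound $O(sT^m)$.

It remains to estimate $\E\,\Xi$. We have
$$
|c_{s_1}(k)|c_{s_2}^*(k)\leq\sum_{\substack{s'\mid(s,k)\\s_2\nmid s'}}s'=\sum_{\substack{s'\mid s\\s_2\nmid s'}}\ \sum_{s''\mid s'}c_{s''}(k).
$$
The function $(1+|u|)^{-2}$ in \eqref{eq:noise} is majorised by a kernel, namely a multiple of the sum of $(\sin\pi u)^2/u^2$ and its translate by $\frac12$. The probabilities of $\vx+Y\vt$ are majorised by $P^{-n}\omega_1(\cdot/P)$, for a fixed weight $\omega_1$. Each $s''$ has fewer prime factors exceeding $T$ than $s$ has. So the induction hypothesis gives $I(s'',\Gamma)\ll1$ for this weight and kernel, whence $\E\,\Xi\ll T^m\Gamma^{-1}P^\eps$. Cauchy's inequality now yields
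$$
I(s,\Gamma)\ll T^{3\delta}\bigl(KT^{-m}+P^\eps(KT^{-m})^{1/2}\bigr)+KT^{-d^2}+P^{-d},
$$
and \eqref{eq:rough} follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:minor}]
Condition \eqref{eq:B1} holds for large $d$. Let $\mathcal S$ be the set of integers that are not $T$-smooth and equal $s(\alpha)$ for some irregular $\alpha$. For $s\in\mathcal S$, let $K_s$ be the least power of $2$ such that $\cH(\alpha)\leq K_s/2$ for all such $\alpha$, and put $\Gamma_s=K_s/s$. Lemma \ref{l:irregular} gives $K_s\leq R^2P\leq P^{d/6}$.

Fix a smooth $\psi:\R\to[0,1]$, supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$. The functions $\psi(P^d(\alpha-a/s)/\Gamma_s)$, for $s\in\mathcal S$ and $(a,s)=1$, have disjoint supports contained in $\mathfrak m$. At a point of $\mathfrak m$ where their sum is not $1$, either $\alpha$ is regular, or $s(\alpha)$ is $T$-smooth and $\cH(\alpha)\leq R^2P$. Proposition \ref{p:smooth} therefore gives
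\begin{equation}\label{eq:reduce}
P^d\int_{\mathfrak m}S(\alpha)\intd\alpha=\sum_{s\in\mathcal S}I(s,\Gamma_s)+O(P^{-d}).
\end{equation}

Consider the $s$ with $K_s=K=P^{\chi d}$, where $0<\chi\leq2\lambda+1/d$. Put
$$
\nu:=\min\{\chi,2\lambda-\chi\},\qquad m:=\lceil(\chi+2\nu)d\rceil+10\delta.
$$
By Lemma \ref{l:irregular} and the bound $s\leq K$, there are $O(P^{\nu d+\eps})$ such $s$. We have $1\leq m\leq d$ and
$$
T^m\geq KP^{2\nu d}T^{9\delta}\geq KT^{8\delta}.
$$
Provided that \eqref{eq:B2} holds, \eqref{eq:rough} shows that these $s$ contribute $O(P^\eps T^{-\delta/2})$ to \eqref{eq:reduce}. There are $O(\log P)$ values of $K$, so this is sufficient.

To verify \eqref{eq:B2}, note that $\binom{m+d}d\leq\exp(d\,\fh(m/d))$ and that $J$ and $\delta$ are $o(d)$. As $d\to\infty$, the logarithm of the right side of \eqref{eq:B2} is therefore at most
$$
d\bigl(\fh(\chi+2\nu)+2\chi\log2+o(1)\bigr),
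$$
uniformly in $\chi$. The function $\fh(\chi+2\nu)+2\chi\log2$ increases for $\chi\leq\lambda$. For $\chi>\lambda$ its derivative is
$$
\log4-\log\Bigl(1+\frac1{4\lambda-\chi}\Bigr),
$$
which is negative since $3\lambda<\frac13$. Its maximum is thus $\fh(3\lambda)+2\lambda\log2$, and this equals $(1-\lambda)\log2$ by \eqref{eq:lambda}. Hence \eqref{eq:B2} follows from $B\geq(2^{1-\lambda}+\eta)^d$ when $d$ is large.
\end{proof}

\begin{remark}\label{remark}
Three features of the argument determine the constant. Differencing $(1-\lambda)d$ times leaves about $R$ denominators of size $R$. We obtain square-root cancellation for each denominator but none between different ones, so we need about $R^3$ sample points, and hence $\exp(d\,\fh(3\lambda)+o(d))$ coefficients. Finally, Lemma \ref{l:weyl} costs a further factor $2^{2\lambda d+o(d)}$. Cancellation between denominators would lower the constant. A subexponential bound would require a different idea, since our treatment of a typical frequency already needs about $d/2$ differences.
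\end{remark}

\section{The major arc asymptotic}\label{s:major}

For $(a,s)=1$ and $\gamma\in\R$, put
$$
S_s(a):=s^{-n}\sum_{\vx\bmod s}e(aF(\vx)/s),\qquad \mathcal J(\gamma):=\int_{\R^n}\omega(\vx)e(\gamma F(\vx))\intd\vx.
$$
The singular series and singular integral are
\begin{equation}\label{eq:SI}
\mathfrak S:=\sum_{s=1}^\infty\sum_{\substack{a\bmod s\\(a,s)=1}}S_s(a),\qquad\mathfrak I:=\int_{\R}\mathcal J(\gamma)\intd\gamma.
\end{equation}

\begin{lemma}\label{l:major}
If $B\geq32d$, then $\mathfrak S$ and $\mathfrak I$ converge absolutely, and
$$
P^d\int_{\mathfrak M}S(\alpha)\intd\alpha=\mathfrak S\mathfrak I+O(Z^{-1}).
$$
\end{lemma}

\begin{proof}
Replace $\vx$ by $\vx+L\vy$ in $S_s(a)$ and $\mathcal J(\gamma)$. Average over $\vy$ modulo $s$ in the first case, and against a fixed bump function on $\R^B$ in the second. For fixed $\vx$, the polynomial $F(\vx+L\vy)$ has leading form $F_*$. So Lemma \ref{l:local} gives
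$$
S_s(a)\ll s^{-4},\qquad\mathcal J(\gamma)\ll(1+|\gamma|)^{-4},
$$
and absolute convergence follows. The major arcs consist of the points $a/s+\gamma P^{-d}$ with $s(1+|\gamma|)\leq Z$, each represented once. At such a point $S(\alpha)-S_s(a)\mathcal J(\gamma)$ is negligible, by Lemma \ref{l:poisson}. The part of $\mathfrak S\mathfrak I$ with $s(1+|\gamma|)>Z$ is
$$
\ll Z^{-1}\sum_{s=1}^\infty s^{-2}\int_{\R}(1+|\gamma|)^{-3}\intd\gamma\ll Z^{-1},
$$
as required.
\end{proof}

Since $Z=P^{1/(4d)}$, Theorem \ref{t:asymp} follows from Lemmas \ref{l:minor} and \ref{l:major}.

To deduce Theorem \ref{t:hasse}, take $\eta=1.908-2^{1-\lambda}>0$, and suppose that \eqref{eq} has non-singular solutions over $\R$ and every $\Q_p$. Choose $\omega\geq0$ to be positive at a non-singular real zero, and supported in a small neighbourhood of it on which $\nabla F\neq\mathbf 0$. By absolute convergence, $\mathfrak S$ is the product of the $p$-adic densities and $\mathfrak I$ is the weighted real density. These are positive by Hensel's lemma and the implicit function theorem, as in \cite{birch}. Hence $N_\omega(F;P)>0$ for large $P$, and every solution counted is non-singular.

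\end{document}
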